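\documentclass[a4paper,10pt]{article}
\usepackage{amssymb,amsmath}

\newcommand{\cR}{\mathcal{R}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\oN}{\overline{\mathcal{N}}}
\newcommand{\oK}{\overline{K}}
\newcommand{\Proj}{\mathbb{P}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\bt}{\mathbf{t}}
\newcommand{\ep}{\varepsilon}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}{Lemma}[section]
\numberwithin{equation}{section}

\begin{document}
\title{Rational Points on Arbitrary Intersections of Three Quadrics}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\section{Introduction}

Let $K$ be a number field, and let $Q_1,Q_2,Q_3$ be linearly independent quadratic forms in $n$ variables over $K$. We shall investigate the Hasse principle and weak approximation for
\[\cR:\; Q_1=Q_2=Q_3=0\]
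in $\Proj^{n-1}$, with no restriction on the singularities. Write $\cR^0$ for the locus of nonsingular zeros, at which the three gradients are linearly independent, and $\cN$ for the $K$-vector space spanned by the forms. The \emph{order} of a space of quadratic forms is the least number of variables in which its members can be written simultaneously. A \emph{pencil} is a space of dimension 2.

For one or two forms the singular case is well understood. The smooth locus of a quadric of rank at least 3 satisfies the Hasse principle and weak approximation. So does the smooth locus of a geometrically integral complete intersection of two quadrics, when the pencil has order at least 7. This was proved by Colliot-Th\'el\`ene, Sansuc and Swinnerton-Dyer \cite{CSS} for order at least 9, by Heath-Brown \cite{HB8} and Molyakov \cite{Mol} for order 8, and recently by Wei \cite{Wei} for order 7.

For three forms the strongest results assume that $\cR=\cR^0$. Under this hypothesis the work of Birch \cite{Birch} and Skinner \cite{Sk} applies for $n\ge 27$, and Heath-Brown \cite{HB3} obtained both properties for $n\ge 19$. For nonsingular systems of $R$ forms over $\Q$, Rydin Myerson \cite{RM} proved an asymptotic formula for $n\ge 9R$, and Kim and Yeon \cite{KY} have now done so for $n\ge 4R+1$. This gives the Hasse principle for nonsingular triples over $\Q$ in 13 variables. When singularities are allowed, the refinements of Birch's theorem by Dietmann \cite{Di} and Schindler \cite{Sch} apply over $\Q$ if every non-zero member of $\cN$ has rank at least 25.

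Our main result holds for 13 variables over every number field, and dispenses with nonsingularity.

\begin{theorem}\label{main}
Suppose that the subspaces of $\cN$ of dimensions $1$, $2$ and $3$ have orders at least $3$, $7$ and $13$ respectively. Then $\cR$ is a geometrically integral complete intersection, and $\cR^0$ satisfies the Hasse principle and weak approximation.
\end{theorem}

For a nonsingular system these orders are at least $n-2$, $n-1$ and $n$, so the theorem of \cite{HB3} is extended to $n\ge 13$. The numbers 3 and 7 cannot be reduced. Take $Q_1=x_1x_2$, or take $Q_1=x_1x_3+x_2x_4$ and $Q_2=x_1x_5+x_2x_6$, and let the remaining forms be isotropic of large rank in separate variables. Then $\cR^0$ has two components with $K$-points, and weak approximation fails.

The geometrically integral intersections of order at least 13 which Theorem \ref{main} omits can be reduced completely to pairs of forms.

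\begin{theorem}\label{rest}
Let $\cR$ be a geometrically integral complete intersection which is not a cone, with $n\ge 13$. If Theorem \ref{main} does not apply, then $\cN$ contains a unique pencil of order $m\le 6$, defining a variety $Y\subset\Proj^{m-1}$. On a suitable dense open subset $\cR'\subseteq\cR^0$, a point of $\prod_v\cR'(K_v)$ lies in the closure of $\cR'(K)$ if and only if its projection to $Y$ lies in the closure of $Y(K)$.
\end{theorem}

Here the Hasse principle can fail for every $n\ge 13$. One may take $Y$ to be the surface of Birch and Swinnerton-Dyer \cite{BSD} in $\Proj^4_{\Q}$, with $Q_3=x_6^2+\ldots+x_{n-1}^2-x_n^2$.

Over totally imaginary fields there is a statement with no geometric hypothesis at all, and with the optimal number of variables.

\begin{theorem}\label{imag}
Let $K$ be totally imaginary. Any three quadratic forms over $K$ in $n\ge 13$ variables which have a non-trivial common zero over every completion have one over $K$. This is false for $n=12$.
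\end{theorem}

The local condition is automatic for $n\ge 17$, see \cite{HBp} and \cite[\S 1]{HB3}. Thus 17 variables always suffice over such a field, compared with the 21 recorded in \cite{HB3}. We do not claim that 13 is optimal in Theorem \ref{main}. For nonsingular systems one expects $n\ge 7$ to be enough, and we have not reached that range.

The proofs divide according to the ranks of the forms in $\oN=\cN\otimes\oK$. When these are large we use the following result, valid for any number of forms.

\begin{theorem}\label{circle}
Let $\cN$ be an $R$-dimensional space of quadratic forms over $K$. Suppose that, for $1\le r\le R$,
\begin{equation}\label{star}
\mbox{every $r$-dimensional subspace of $\oN$ contains a form of rank $\ge 4r+1$.}
\end{equation}
Then the projective variety defined by $\cN$ satisfies the Hasse principle and weak approximation on its locus of nonsingular zeros.
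\end{theorem}

The scheme of proof for Theorem \ref{circle} is that of Kim and Yeon \cite{KY}. One bounds the exponential sum by a height function on lattices, as in the work of G\"otze \cite{Go}, and estimates a fractional moment by the method of Eskin, Margulis and Mozes \cite{EMM}. Kim and Yeon derive the necessary real sublevel estimates from dimension bounds which use nonsingularity. We replace their real flow by a chain of sublattices of $p$-power index. This leaves only a point count over $\F_p$, for which (\ref{star}) suffices.

When (\ref{star}) fails for three forms, we show that $\cR$ has a fibration over $K$ into quadrics or intersections of two quadrics, to which the results quoted above apply. The use of such fibrations, and of projection from a singular point, goes back to the treatment of two forms in \cite{CSS}.

We end with some terminology. A geometrically integral $K$-variety is \emph{good} if its smooth locus $W$ has $W(K)$ dense in $\prod_vW(K_v)$. The product may be empty, so this expresses both the Hasse principle and weak approximation. By the implicit function theorem, smooth local points can be moved into any dense open subset. Hence goodness is a birational invariant. It is also unaffected by taking a product with an affine space, or by passing to a cone.

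\section{Geometric Preliminaries}

We regard our forms as defined on an $n$-dimensional space $V$, and write $X\subset V$ for the affine cone over $\cR$. Let $Q(x,y)$ be the symmetric bilinear form with $Q(x,x)=Q(x)$, and $\ker Q$ its radical. The \emph{rank} of a space of forms is the largest rank of a member over the algebraic closure. Over an infinite field it is attained by a general rational member. We shall change the basis $Q_1,Q_2,Q_3$ of $\cN$ whenever convenient.

We start with three standard facts, compare \cite[\S 1]{CSS}.

\begin{lemma}\label{rank}
The following hold in characteristic different from $2$.
\begin{enumerate}
\item[(i)] Restriction to a subspace of codimension $e$ lowers the rank of a form by at most $2e$.
\item[(ii)] If $\cM$ has rank $\rho$ and $Q\in\cM$ has rank $\rho_0$, then every member of $\cM$ has rank at most $\rho-\rho_0$ on $\ker Q$. In particular $\cM$ vanishes on $\ker Q$ if $\rho_0=\rho$.
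\item[(iii)] A pencil of rank at least $5$, whose non-zero members over the algebraic closure all have rank at least $3$, defines a geometrically integral complete intersection.
\end{enumerate}
\end{lemma}

For (i), one deletes $e$ rows and $e$ columns of a matrix. For (ii), let $V_0$ be a complement to $\ker Q$, and let $Q'\in\cM$ be nondegenerate on a $j$-dimensional subspace $V_1\subseteq\ker Q$. The determinant of $Q+tQ'$ on $V_0\oplus V_1$ has a non-zero term in $t^j$, so $\rho\ge\rho_0+j$. For (iii), take generators $Q,Q'$ with $Q$ of rank at least 5. The polynomial ring modulo $Q$ is factorial, by the Klein--Nagata theorem. The image of $Q'$ is irreducible, since no $Q'-cQ$ is a product of linear forms, and hence is prime.
\bigskip

Next we establish the geometric assertion in Theorem \ref{main}.

\begin{lemma}\label{integral}
Under the hypotheses of Theorem \ref{main}, every non-zero subspace of $\cN$ defines a geometrically integral complete intersection.
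\end{lemma}

The hypotheses persist over $\oK$. Indeed there is at most one pencil in $\oN$ of order at most 6, since two would give $\cN$ order at most 12. Such a pencil would therefore be defined over $K$, so there is none. It follows that there is at most one non-zero form of rank at most 2, up to scalars, and this too would be defined over $K$.

We now work over $\oK$. Suppose that $\cR$ contains an integral variety $Z$, either of codimension at most 2 in $\Proj^{n-1}$, or of codimension 3 and degree at most 4. Let its linear span $L$ have codimension $e$, and let $Z$ have codimension $c$ in $L$, so that $c+e\le 3$. If an $r$-dimensional space of forms has order $m$ on $L$, then its own order is at most $m+e(r+1)$. Each value of $c$ now gives a contradiction.

If $c=0$ then $\cN$ has order at most 12. If $c=1$ then the quadratic forms on $L$ vanishing on $Z$ span at most one dimension. Thus some pencil vanishes on $L$, and has order at most 6.

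If $c=2$ then $e\le 1$, and our three forms remain independent on $L$, since no non-zero member of $\oN$ has rank at most 2. They are irreducible on $L$ because $Z$ spans $L$. Two of them cut out a complete intersection of degree 4, which strictly contains $Z$ because the third form is not in their ideal. Hence $Z$ has degree 3. By the classification of varieties of minimal degree \cite{EH}, its ideal in $L$ is generated by the $2\times2$ minors of a $2\times 3$ matrix of linear forms. Thus $\cN$ has order at most $6+4$.

If $c=3$ then $e=0$ and $Z$ again has minimal degree. Its ideal is generated by the $2\times 2$ minors of a $2\times 4$ or a symmetric $3\times 3$ matrix of linear forms, so that $\cN$ has order at most 8.

Thus $\cR$ is a complete intersection of degree 8, whose reduced components have degree at least 5. It is therefore irreducible and generically reduced, and being Cohen--Macaulay it is integral. Finally, a positively graded ring is a domain if its quotient by a homogeneous non-zero-divisor $f$ of positive degree is a domain, since one can cancel $f$ from any homogeneous relation $gh=0$. This deals with the proper subspaces of $\cN$.
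\bigskip

We shall need to know when a failure of (\ref{star}) can be seen over $K$.

\begin{lemma}\label{descend}
Suppose that $\cN$ has dimension $3$ and order $n\ge 13$.
\begin{enumerate}
\item[(i)] If a non-zero member of $\oN$ has rank at most $4$, then $\cN$ contains either a non-zero form of rank at most $4$ or a pencil of order at most $8$.
\item[(ii)] Suppose that $\cN$ has rank at least $n-1$, and that all non-zero members of $\oN$ have rank at least $5$. If some pencil in $\oN$ of rank at most $8$ is not defined over $K$, then $X$ contains a $2$-dimensional $K$-subspace lying in the kernel of a non-zero member of $\cN$.
\end{enumerate}
\end{lemma}

For (i), the span of the forms of rank at most 4 is defined over $K$. If it has dimension $r$ then it has order at most $4r$, whence $r=1$ or $2$.

For (ii), let $\rho$ be the rank of $\cN$, and let $M(t)$ be the matrix of $t_1Q_1+t_2Q_2+t_3Q_3$. Suppose that $M(t)$ has rank at most $j<\rho$ on an irreducible plane curve $G(t)=0$. The Smith normal form over the local ring at $G$ shows that
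\begin{equation}\label{minor}
G^{\rho-j}\mbox{ divides every $\rho\times\rho$ minor of }M(t).
\end{equation}
If three distinct lines $G_i=0$ gave pencils of rank at most 8, we would have $3(\rho-8)\le\rho$. This forces $\rho=12$ and $n=13$. The adjugate of $M(t)$ would then be $(G_1G_2G_3)^4C$ with a constant matrix $C\ne 0$. Thus $M(t)C=0$ identically, although $\cN$ has order $n$.

Hence there are exactly two such pencils, and they are conjugate. They meet in the span of a form $Q\in\cN$, of rank $\rho_0\ge 5$ say. By Lemma \ref{rank}(ii) a second generator of either pencil has rank at most $8-\rho_0$ on $\ker Q$. The common radical of the restrictions of $\cN$ to $\ker Q$ therefore has dimension at least
\[n-\rho_0-2(8-\rho_0)=n-16+\rho_0\ge 2.\]
It is defined over $K$ and lies in $X$, which proves the lemma.
\bigskip

Lastly we describe projection from a singular zero $a\ne0$ over a field $k$, when $\cN$ has order $n$. Put $\ell_i(x)=Q_i(a,x)$, so that
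\[Q_i(x+za)=Q_i(x)+2z\ell_i(x).\]
The forms $\ell_i$ span a space of dimension 1 or 2, and we say accordingly that $a$ is of the \emph{first} or \emph{second kind}.

For a zero of the first kind we may suppose that $\ell_1=\ell_2=0$. Solving the third equation for $z$ identifies the open subset $\ell_3\ne0$ of $X$ with the open subset $\ell_3\ne 0$ of the variety $Q_1=Q_2=0$ in $V/ka$.

For a zero of the second kind we may suppose that $\ell_3=0$. For $\bt\in\Proj^1$ write $Q_{\bt}=t_1Q_1+t_2Q_2$, and let $T_{\bt}$ be the hyperplane $t_1\ell_1+t_2\ell_2=0$. Both $Q_3$ and $Q_{\bt}$ descend to $T_{\bt}/ka$, and we define
\begin{equation}\label{Yt}
Y_{\bt}=\{x\in T_{\bt}/ka:\,Q_3(x)=Q_{\bt}(x)=0\}.
\end{equation}
Each point of $X$ with $(\ell_1,\ell_2)\ne 0$ lies in a unique $T_{\bt}$, so this open set maps to $\Proj^1$. On solving the remaining equation for $z$, we see that the fibre over $\bt$ is isomorphic to the open subset $(\ell_1,\ell_2)\ne0$ of $Y_{\bt}$. Parts (i) and (iii) of Lemma \ref{rank} give the following.

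\begin{lemma}\label{fibres}
Suppose that, over $\overline{k}$, every non-zero member of $\cN$ has rank at least $5$ and every pencil has rank at least $7$. Then each $Y_{\bt}$ is a geometrically integral complete intersection.
\end{lemma}

\section{Systems of Large Rank}

In this section we prove Theorem \ref{circle}. As in \cite{Sk} we restrict scalars, considering the forms ${\rm Tr}_{K/\Q}Q$ for $Q\in\cN$. Over $\overline{\Q}$ these make up the direct sum of the conjugates of $\oN$, in disjoint sets of variables. An $r$-dimensional subspace has projections of dimensions $r_j$ with $\sum r_j\ge r$. Its general member has rank at least $\sum_{r_j>0}(4r_j+1)\ge 4r+1$, so that (\ref{star}) is preserved. A nonsingular zero of the new system at a place of $\Q$ amounts to a nonsingular zero of the old one at each place above it.

We may therefore work with integral forms $Q_1,\ldots,Q_R$ over $\Q$, satisfying (\ref{star}), and having nonsingular zeros $x_p\in\Z_p^n$ and $x_\infty\in\mathbb{R}^n$. Let $D$ be any positive integer, and choose $x_0\in\Z^n$ with $x_0\in x_p+D\Z_p^n$ for all $p$. It suffices to find an integral zero $x\equiv x_0\pmod D$ whose direction is arbitrarily close to that of $x_\infty$.

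Set $f_i(y)=Q_i(Dy+x_0)$, with quadratic part $\frac12y^TM_iy$, and write $M(\alpha)=\sum\alpha_iM_i$. The $M_i$ are linearly independent symmetric integer matrices. Let $w\ge0$ be smooth, positive at $x_\infty$, and supported in a small neighbourhood of $x_\infty$ on which the gradients of the $Q_i$ are independent. For $P>2$ put
\[S(\alpha)=\sum_{y\in\Z^n}w(y/P)e(\alpha\cdot f(y)),\qquad
N(P)=\int_{[0,1]^R}S(\alpha)\,d\alpha.\]
We have to show that $N(P)>0$ for large $P$. We fix the exponents
\[s=\frac{2R}{4R+1},\qquad \sigma=2s<1.\]

The hypothesis (\ref{star}) enters through the following count.

\begin{lemma}\label{count}
Let $p$ be a sufficiently large prime, and let $W\subseteq\F_p^n\times\F_p^n$ be a subspace of dimension $k$. For $b\in\F_p^R$ let $\rho(b)$ be the rank of
\[\tau_b:W\to\F_p^n,\qquad (h,z)\mapsto z-M(b)h.\]
Then
\[\sum_{b\in\F_p^R}p^{s(k/2-\rho(b))}\le Cp^{sn/2},\]
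where $C\ge 1$ depends only on $n$ and $R$.
\end{lemma}

Condition (\ref{star}) is a first-order statement about the $M_i$. Hence, for large $p$, every $r$-dimensional subspace of $\overline{\F}_p^R$ with $r\ge1$ contains a vector $c$ for which $M(c)$ has rank at least $4r+1$.

Fix $\rho$ and extend scalars to $\overline{\F}_p$. The set $\rho(b)\le\rho$ is defined by minors of bounded degree, so by B\'ezout's theorem the degrees of its irreducible components have bounded sum. Let $Z$ be a component, of dimension $r$ say, containing a point $b$ with $\rho(b)=\rho$. Since $Z$ has at most $(\deg Z)p^r$ points in $\F_p^R$, it is enough to show that
\begin{equation}\label{need}
r+s(k/2-\rho)\le sn/2.
\end{equation}
The kernel of $\tau_b$ projects isomorphically onto a space $U$ of vectors $h$, with $\dim U=k-\rho\le n$. This proves (\ref{need}) when $r=0$.

If $r\ge1$, the Zariski tangent space to $Z$ at $b$ has dimension at least $r$. It therefore contains a vector $c$ for which $M(c)$ has rank at least $4r+1$. The minors of size $\rho+1$ vanish to first order in the direction $c$, which means that $M(c)U$ lies in the image of $\tau_b$. Thus
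\[\rho\ge\dim M(c)U\ge (k-\rho)-(n-4r-1).\]
Hence $k/2-\rho\le (n-4r-1)/2$, and (\ref{need}) follows since $s\ge 2r/(4r+1)$.
\bigskip

For $m\ge0$ and $a\in\Z^R$ we now consider the lattice
\[\Lambda_m(a)=\{(h,\xi)\in\Z^{2n}:\,\xi\equiv M(a)h\pmod{p^m}\}.\]
For a subspace $W\subseteq\Q^{2n}$ of dimension $k$ we define
\[\delta_m(a,W)=\frac{p^{mk/2}}{\det(W\cap\Lambda_m(a))},\qquad
H_m(a)=\max_W\delta_m(a,W),\]
the zero lattice having determinant 1.

\begin{lemma}\label{height}
With $p$ and $C$ as in Lemma \ref{count}, we have
\[\sum_{a\bmod p^m}H_m(a)^s\ll_p\big((2n+1)Cp^{sn/2}\big)^m.\]
\end{lemma}

Identify $\Z^{2n}$ with $\Lambda_m(a)$ by $(h,z)\mapsto(h,M(a)h+p^mz)$. The sublattice $\Lambda_{m+1}(a+p^mb)$ is then given by $z\equiv M(b)h\pmod p$. Since $W\cap\Lambda_m(a)$ is primitive in $\Lambda_m(a)$, its reduction modulo $p$ has dimension $k$. If $\rho(b)$ is the rank attached to this reduction in Lemma \ref{count}, then $W\cap\Lambda_{m+1}(a+p^mb)$ has index $p^{\rho(b)}$ in $W\cap\Lambda_m(a)$. Therefore
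\begin{equation}\label{step}
\delta_{m+1}(a+p^mb,W)=p^{k/2-\rho(b)}\delta_m(a,W).
\end{equation}
The factor on the right lies between $p^{-n}$ and $p^n$.

To handle the maximum over $W$ we use the weights of \cite[\S 5]{EMM}. Put $\theta=p^{-2n-1}$ and
\[\phi_m(a,W)=\theta^{k(2n-k)}\delta_m(a,W),\qquad F_m(a)=\max_W\phi_m(a,W).\]
By \cite[Lemma 5.6]{EMM} we have $\delta(W)\delta(W')\le\delta(W\cap W')\delta(W+W')$, where we have suppressed $m$ and $a$. If $W\ne W'$ both have dimension $k$, and meet in dimension $k-j$, this gives
\[\phi(W)\phi(W')\le\theta^{2j^2}\phi(W\cap W')\phi(W+W')\le\theta^2F_m(a)^2.\]
Thus at most one subspace of each dimension has $\phi_m(a,W)>\theta F_m(a)$.

By (\ref{step}) we have $F_{m+1}(a+p^mb)\ge p^{-n}F_m(a)$. Any $W$ attaining the former maximum therefore has $\phi_m(a,W)\ge p^{-2n}F_m(a)>\theta F_m(a)$. So it belongs to a set of at most $2n+1$ subspaces which does not depend on $b$. Applying (\ref{step}) and Lemma \ref{count} to each of these, we obtain
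\[\sum_{b\bmod p}F_{m+1}(a+p^mb)^s\le(2n+1)Cp^{sn/2}F_m(a)^s.\]
Since $F_0=1$ and $H_m\le\theta^{-n^2}F_m$, the lemma follows by induction.
\bigskip

We can now estimate $S(\alpha)$. Here $|\cdot|$ is the maximum norm, and $\|\cdot\|$ is the distance to the nearest integer vector.

\begin{lemma}\label{moment}
For every $\ep>0$ we have
\begin{equation}\label{mom}
\int_{[0,1]^R}|S(\alpha)|^\sigma d\alpha\ll_\ep P^{\sigma n-2R+\ep}.
\end{equation}
Moreover, if $0<\eta<1$ and $P$ is large, then either $S(\alpha)\ll P^{n-\eta/2}$, or there is a positive integer $q\ll P^{R\eta}$ with $\|q\alpha\|\ll P^{R\eta-2}$.
\end{lemma}

Let $\nu(\alpha)$ be the number of $h\in\Z^n$ with $|h|\le P$ and $\|M(\alpha)h\|\le P^{-1}$. Differencing and Poisson summation give
\[|S(\alpha)|^2\ll P^n\sum_{|h|\ll P}\;\sum_{u\in\Z^n}(1+P|M(\alpha)h-u|)^{-n-1}.\]
On taking differences one sees that any translate of the box $|h|\le P/2$, $|\xi|\le 1/(2P)$ contains at most $\nu(\alpha)$ of the points $(h,M(\alpha)h-u)$. Hence
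\begin{equation}\label{weyl}
|S(\alpha)|^2\ll P^n\nu(\alpha).
\end{equation}

Fix a large prime $p$ with $(2n+1)C\le p^{\ep/2}$, and choose $m$ with $P^2\le p^m<pP^2$. If $|\alpha-ap^{-m}|\le p^{-m}$, each $h$ counted by $\nu(\alpha)$ gives a point $(h,\xi)\in\Lambda_m(a)$ of length $O_p(p^{m/2})$. Let $\lambda_i$ be the Euclidean successive minima of this lattice. Then
\[\nu(\alpha)\ll_p\prod_{i=1}^{2n}\Big(1+\frac{p^{m/2}}{\lambda_i}\Big)
\ll\max_k\frac{p^{mk/2}}{\lambda_1\cdots\lambda_k}\le H_m(a).\]
Lemma \ref{height} now yields $\int\nu(\alpha)^sd\alpha\ll_\ep P^{sn-2R+\ep}$, and (\ref{mom}) follows from (\ref{weyl}).

For the second assertion we may assume that $\nu(\alpha)\ge P^{n-\eta}$. Let $\beta$ be the $(i,j)$ entry of $M(\alpha)$. Some line parallel to the $j$-th axis contains $\gg P^{1-\eta}$ of the vectors $h$. Taking differences, the unimodular lattice
\[\{(t/P,\,P(t\beta-u)):\,t,u\in\Z\}\]
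has $\gg P^{1-\eta}$ points in $[-2,2]^2$. Its second minimum is $\gg1$, so its first is $\ll P^{\eta-1}$. Thus there is an integer $t$ with $1\le t\ll P^\eta$ and $\|t\beta\|\ll P^{\eta-2}$. We apply this to $R$ entries which are independent as linear forms in $\alpha$. For $q$ we take the product of the resulting integers $t$, multiplied by the absolute value of the determinant of these linear forms. This proves the lemma.
\bigskip

Let $\mathfrak{M}(T)$ be the union, modulo $\Z^R$, of the boxes $|\alpha-a/q|\le TP^{-2}$ with $q\le T$ and $(a,q)=1$. When $2T^3<P^2$ the boxes are disjoint, with total measure $O(T^{2R+1}P^{-2R})$. Splitting $S(\alpha)$ into residue classes and comparing sums with integrals, we find that on these boxes
\begin{equation}\label{major}
S(a/q+P^{-2}\gamma)=P^nS_{a,q}I(\gamma)+O(P^{n-1}T^2),
\end{equation}
where
\[S_{a,q}=q^{-n}\sum_{y\bmod q}e(a\cdot f(y)/q),\qquad
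I(\gamma)=\int w(y)e(\tfrac12y^TM(\gamma)y)\,dy.\]
Differencing, and the independence of the $M_i$, show that
\begin{equation}\label{decay}
\begin{split}
|S_{a,q}|^2&\le q^{-n}\#\{h\bmod q:\,q\mid M(a)h\}\ll q^{-1},\\
|I(\gamma)|^2&\ll\int_{|h|\ll1}(1+|M(\gamma)h|)^{-2}dh\ll|\gamma|^{-1}.
\end{split}
\end{equation}

We first take $P=T^A$ with a large constant $A$. Then (\ref{mom}) and (\ref{major}) give
\[\Big(\sum_{q\le T}\sum_{\substack{a\bmod q\\(a,q)=1}}|S_{a,q}|^\sigma\Big)
\int_{|\gamma|\le T}|I(\gamma)|^\sigma d\gamma
\ll_\ep P^\ep+T^{2R+1}(T^2/P)^\sigma\ll_\ep T^{A\ep}.\]
Both factors on the left are $\gg1$, so each is $O_\ep(T^{A\ep})$. Since $\sigma<1$, we may combine this with (\ref{decay}) on dyadic ranges. It follows that
\[\mathfrak{S}=\sum_{q=1}^\infty\sum_{\substack{a\bmod q\\(a,q)=1}}S_{a,q}
\qquad\mbox{and}\qquad\mathfrak{J}=\int_{\mathbb{R}^R}I(\gamma)\,d\gamma\]
converge absolutely.

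Thus $\mathfrak{S}$ is the absolutely convergent product of the $p$-adic densities of $f=0$. Each is positive, by Hensel's lemma at $(x_p-x_0)/D$. The quadratic parts of the $f_i$ define a submersion on the support of $w$. The push-forward of $w(y)dy$ therefore has a smooth density, positive at the origin, and by Fourier inversion its value there is $\mathfrak{J}$. Hence $\mathfrak{S}\mathfrak{J}>0$.

Finally we take $T=P^{2R\eta}$, with $\eta>0$ so small that $T^{2R+3}=o(P)$. By (\ref{major}) the contribution of $\mathfrak{M}(T)$ to $N(P)$ is $(\mathfrak{S}\mathfrak{J}+o(1))P^{n-2R}$. By the two parts of Lemma \ref{moment} its complement contributes
\[\ll_\ep P^{(1-\sigma)(n-\eta/2)}P^{\sigma n-2R+\ep}=o(P^{n-2R})\]
for small enough $\ep$. Thus $N(P)>0$ for large $P$, and Theorem \ref{circle} is proved.

\section{Fibrations of $\cR$}

We return to three forms. Two known results will be used repeatedly. First, a geometrically integral quadric, affine or projective, is good. If its homogeneous equation has rank at least 5 it has smooth points at every finite place. Secondly, a geometrically integral complete intersection defined by a pencil of order at least 7 is good. For this see \cite[Theorems A and 3.11]{CSS}, \cite[Theorem 1]{HB8}, \cite[Theorem 3.8]{Mol} and \cite[Theorem 1.1]{Wei}. We need the last reference only when $\cN$ has a pencil of order exactly 7.

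We combine these using the elementary fibration principle, compare \cite[Proposition 3.9]{CSS}.

\begin{lemma}\label{fib}
Let $\pi:W\to B$ be a dominant morphism of geometrically integral $K$-varieties. Suppose there are a dense open set $B'\subseteq B$ and a finite set of places $\Sigma_0$ such that each fibre over $B'(K)$ is geometrically integral and good, and has smooth $K_v$-points for all $v\notin\Sigma_0$.

Then, for some smooth dense open $W'\subseteq W$, a point of $\prod_vW'(K_v)$ lies in the closure of $W'(K)$ if and only if its image lies in the closure of $B(K)$. In particular $W$ is good if $B$ is good.
\end{lemma}

By generic smoothness we may choose $W'$ to map smoothly into the smooth locus of $B'$. One implication follows by continuity. For the other, take a family $(x_v)$ whose image can be approximated, and a non-empty finite set of places $\Sigma\supseteq\Sigma_0$. Choose $b\in B'(K)$ close to $\pi(x_v)$ for $v\in\Sigma$. By the implicit function theorem the fibre $W'_b$ has $K_v$-points close to $x_v$ for these $v$. It has $K_v$-points at the other places by hypothesis. Since it is good, it contains a $K$-point giving the required approximation.
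\bigskip

For the rest of this section we assume the hypotheses of Theorem \ref{main}. After discarding redundant variables we may suppose that $\cN$ has order $n\ge13$. By Lemma \ref{integral} every non-zero subspace of $\cN$ generates a prime ideal, and the variety it defines lies in no hyperplane. For a proper subspace this variety is good, by the two results above.

\begin{lemma}\label{linear}
The cone $X$ is good in each of the following cases.
\begin{enumerate}
\item[(i)] There is a singular zero of the first kind over $K$.
\item[(ii)] There is a $2$-dimensional $K$-subspace $A\subset X$ lying in the kernel of a non-zero member of $\cN$.
\end{enumerate}
\end{lemma}

In case (i) we have seen that $X$ is birational to the variety of a pencil in $\cN$, and this is good.

For (ii) we may assume that (i) does not apply, and that $A\subseteq\ker Q_3$. We may also arrange that
\begin{equation}\label{alt}
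\mbox{$Q_3$ has rank at least 5, or $\cN$ has rank at least 9.}
\end{equation}
Indeed $\cN$ has rank at least 5, since its order exceeds 12. If its rank is at most 8, we replace $Q_3$ by a member of maximal rank and take $A$ in its kernel, using Lemma \ref{rank}(ii).

Let $a_1,a_2$ be a basis of $A$, and put $\ell_{ij}(x)=Q_i(a_j,x)$ for $i,j\le2$. These linear forms vanish on $A$, and
\begin{equation}\label{lin}
Q_i(x+z_1a_1+z_2a_2)=Q_i(x)+2z_1\ell_{i1}(x)+2z_2\ell_{i2}(x)\qquad(i=1,2).
\end{equation}
Let $\Delta=\det(\ell_{ij})$. If $\Delta$ does not vanish identically on $X$, we can solve for $z_1,z_2$. Then $X$ is birational to the quadric $Q_3=0$ in $V/A$, and is good.

Otherwise $\Delta\in\cN$, since the ideal is prime. As $A\subseteq\ker\Delta$ and (i) does not apply, we have $\Delta=cQ_3$. If $c=0$, unique factorization shows that the rows or the columns of $(\ell_{ij})$ are linearly dependent over $K$. The first alternative would give case (i), and the second would make the order of $\cN$ less than $n$. Hence $c\ne0$. Thus $Q_3$ has rank 3 or 4, and $\cN$ has rank at least 9 by (\ref{alt}).

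On a dense open subset of $X$ the matrix $(\ell_{ij})$ has rank 1, and its left kernel defines a morphism to $\Proj^1$. For $\bt\in\Proj^1$ let $E_{\bt}$ be the subspace
\[t_1\ell_{11}+t_2\ell_{21}=t_1\ell_{12}+t_2\ell_{22}=0.\]
On $E_{\bt}$ the form $Q_3$ vanishes, while $t_1Q_1+t_2Q_2$ descends to $E_{\bt}/A$. For general $\bt$ the latter form has rank at least $9-4=5$ there, by Lemma \ref{rank}(i). The $\ell_{ij}$ span at least three dimensions, so they do not all vanish identically on $E_{\bt}$. Wherever their matrix is non-zero, (\ref{lin}) shows that the remaining equation is a non-trivial linear equation in $z_1,z_2$. Thus the general fibre is birational to the product of an affine line and a quadric of rank at least 5. Lemma \ref{fib} completes the proof.
\bigskip

The next lemma deals with pencils of small rank.

\begin{lemma}\label{pencil}
Let $U\subseteq\ker Q_1$ be a $K$-subspace of dimension $d\ge5$ on which $Q_2$ vanishes. Then $X$ is good in each of the following cases.
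\begin{enumerate}
\item[(i)] We have $U\subseteq\ker Q_2$.
\item[(ii)] We have $d\ge7$.
\item[(iii)] The variety $\cR$ has no singular $K$-point.
\end{enumerate}
\end{lemma}

In case (i) we may assume that $Q_3$ is nondegenerate on $U$, by Lemma \ref{linear}(i). We project $X$ to the good variety $Q_1=Q_2=0$ in $V/U$. The fibres are affine quadrics whose quadratic part has rank $d\ge5$, so Lemma \ref{fib} applies.

In the other cases we may assume that $U\not\subseteq\ker Q_2$, and we project $X$ to the quadric $B:Q_1=0$ in $V/U$. For $b$ in a dense open subset of $B$, the space
\[U_b=\{u\in U:\,Q_2(u,b)=0\}\]
is a hyperplane in $U$. On lifting $b$ to $V$, the fibre becomes
\[\{u\in U:\,2Q_2(u,b)+Q_2(b)=0,\ Q_3(u+b)=0\}.\]
This is an affine quadric in a translate of $U_b$, with quadratic part $Q_3|_{U_b}$. By Lemma \ref{fib} it suffices to show that its homogeneous equation has rank at least 5, for all $K$-points $b$ in a dense open set.

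In case (ii) we observe that the radical of $Q_3|_{U_b}$ is a $K$-subspace of $X\cap\ker Q_1$. By Lemma \ref{linear}(ii) we may assume that it has dimension at most 1. The rank is then at least $d-2\ge5$.

In case (iii) the form $Q_3$ is anisotropic on $U$, since a zero would be a singular $K$-point of $\cR$. Hence $Q_3|_{U_b}$ is nondegenerate, and after translation the fibre is $Q_3|_{U_b}=c$ for some $c\in K$. If $c=0$ the fibre has a singular $K$-point. By generic smoothness the smooth locus of $X$ is smooth over a dense open subset of $B$. For $b\ne 0$ in that subset, our point would thus give a singular $K$-point of $\cR$. Hence $c\ne0$, and the homogeneous equation has rank $d\ge5$.
\bigskip

We turn to individual forms of small rank.

\begin{lemma}\label{four}
If some non-zero member of $\oN$ has rank at most $4$, then $X$ is good.
\end{lemma}

A pencil in $\cN$ of order at most 8 is covered by Lemma \ref{pencil}(i). By Lemma \ref{descend}(i) we may therefore suppose that $Q_1$ has rank at most 4, so that $Z=\ker Q_1$ has dimension at least 9. By Lemmas \ref{rank}(ii) and \ref{linear}(ii) we may assume that the restriction of $\cN$ to $Z$ has rank at least $\dim Z-1\ge8$.

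Suppose that some non-trivial combination of $Q_2$ and $Q_3$ over $\oK$ has rank at most 2 on $Z$. It is unique up to scalars, since otherwise $\cN$ would have rank at most 4 on $Z$. We may thus take it to be $Q_2$, defined over $K$. The radical of $Q_2|_Z$ has dimension at least 7, and Lemma \ref{pencil}(ii) applies.

Otherwise, by Lemma \ref{rank}(iii), the equations $Q_2=Q_3=0$ define a geometrically integral complete intersection $Y_\infty\subset\Proj(Z)$. By the Lang--Weil estimate and Hensel's lemma it has smooth $K_v$-points outside a finite set of places $\Sigma_0$. We project $X$ to the quadric $Q_1=0$ in $V/Z$. The fibre over a $K$-point $b\ne0$ is $Y_b-Y_\infty$, where $Y_b$ is given by $Q_2=Q_3=0$ in $\Proj(Z+Kb)$. Lemma \ref{rank}(iii) applies to $Y_b$ too, and its pencil has order at least 8, so that $Y_b$ is good. Smooth points of $Y_\infty$ are smooth on $Y_b$. Thus every such fibre has smooth $K_v$-points for $v\notin\Sigma_0$, and Lemma \ref{fib} gives the result.

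\section{Completion of the Proofs}

We begin with Theorem \ref{main}, keeping the conventions of the previous section. Suppose that $X$ is not good. By Lemma \ref{four}, every non-zero member of $\oN$ has rank at least 5. By Lemmas \ref{rank}(ii) and \ref{linear}(ii), the rank of $\cN$ is at least $n-1\ge12$. Lemmas \ref{descend}(ii) and \ref{linear}(ii) then show that every pencil in $\oN$ of rank at most 8 is defined over $K$.

Given such a pencil, of rank $\rho$ say, we choose generators $Q_1,Q_2$ with $Q_1$ of rank $\rho$. The space $U=\ker Q_1$ then satisfies the initial conditions of Lemma \ref{pencil}, with $d=n-\rho\ge5$. Part (ii) of that lemma shows that $\rho\ge7$. Thus the hypotheses of Lemma \ref{fibres} hold.

We claim that $\cR$ has no singular $K$-point. Such a point would be of the second kind, by Lemma \ref{linear}(i), and would give the family (\ref{Yt}) over $\Proj^1$. Each $Y_{\bt}$ is geometrically integral. For general $\bt\in\Proj^1(K)$ its pencil has rank at least $12-2=10$, so that it is good.

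For $v$ outside a fixed finite set, the point remains a zero of the second kind modulo $v$, and the rank hypotheses of Lemma \ref{fibres} also persist. The reduction of $Y_{\bt}$ is then a geometrically integral complete intersection for every $\bt\in\Proj^1(K)$. The Lang--Weil estimate is uniform in $\bt$. Together with Hensel's lemma, it gives smooth $K_v$-points on all the $Y_{\bt}$ for $v$ outside a finite set independent of $\bt$. Lemma \ref{fib} would now show that $X$ is good, which proves the claim.

It follows from Lemma \ref{rank}(ii) that $\cN$ has rank $n\ge13$, and from Lemma \ref{pencil}(iii) that every pencil in $\oN$ has rank at least 9. Thus (\ref{star}) holds, and Theorem \ref{circle} shows that $X$ is good after all. This proves Theorem \ref{main}.
\bigskip

In Theorem \ref{rest} the ideal of $\cR$ is prime over $\oK$ and contains no linear form. Hence all non-zero members of $\cN$ have rank at least 3. If Theorem \ref{main} does not apply there is therefore a pencil $\langle Q_1,Q_2\rangle$ of order $m\le6$. As in the proof of Lemma \ref{integral}, it is unique and defines a geometrically integral complete intersection $Y$.

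Let $U$ be the common kernel of the pencil, so that $\dim U\ge7$. The fibre of the projection over $[b]\in Y$ is $\{u\in U:\,Q_3(u+b)=0\}$. If $Q_3|_U$ is nondegenerate this is a quadric of rank at least 7. Otherwise take $a\ne0$ in its radical. Then $Q_3(a,\cdot)$ is a non-zero linear form on $V/U$, because $\cR$ is not a cone, and the fibre is an affine space whenever $Q_3(a,b)\ne0$. In either case the theorem follows from Lemma \ref{fib}.
\bigskip

For Theorem \ref{imag} we need to pass from arbitrary local zeros to nonsingular ones.

\begin{lemma}\label{local}
Let $F$ be a $p$-adic field. If a $3$-dimensional space of quadratic forms over $F$ in $n$ variables has rank $n$, satisfies (\ref{star}), and has a non-trivial zero, then it has a nonsingular zero.
\end{lemma}

Consider first a pencil of order at least 9, in which every non-zero member has rank at least 3 and a nonsingular zero over $F$. We claim that the pencil has a nonsingular zero. After discarding redundant variables, Demyanov's theorem \cite{De} gives a non-trivial zero $z$. If $z$ is singular we choose generators $Q,Q'$ with $z\in\ker Q$ and $z\notin\ker Q'$. The nonsingular $F$-zeros of $Q$ are Zariski-dense in its quadric, so one of them, $x$ say, has $Q'(z,x)\ne0$. Adding a suitable multiple of $z$ to $x$ gives a nonsingular zero of the pencil.

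Now let $a$ be a singular zero of our three forms. The claim applies to every pencil among them, since a form of rank at least 5 has a nonsingular zero over $F$. These pencils define geometrically integral varieties by Lemma \ref{rank}(iii), so their nonsingular $F$-zeros are Zariski-dense. If $a$ is of the first kind, projection from $a$ now gives the result.

Suppose then that $a$ is of the second kind. By Lemma \ref{fibres} it is enough to find a nonsingular $F$-point on some $Y_{\bt}$. Indeed such a point can be moved into the set $(\ell_1,\ell_2)\ne0$. It then gives a nonsingular point of the hyperplane section $X\cap T_{\bt}$, and hence of $X$.

Only finitely many forms in our space have rank at most 6, up to scalars. For by (\ref{minor}), an irreducible curve of such forms would have degree at most $n/(n-6)<2$, and a line is excluded by (\ref{star}). So for all but finitely many $\bt$, the pencil defining $Y_{\bt}$ has rank at least $n-2\ge11$, and its members other than multiples of $Q_3$ have rank at least 5.

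Choose a general $F$-zero $x$ of $Q_3$, and let $\bt$ be such that $x\in T_{\bt}$. The quadric $Q_3=0$ is geometrically integral of rank at least 5, with dense $F$-points. We can therefore ensure that $\bt$ avoids the exceptional values, and that $Q_3(x,\cdot)$ is not in the span of $\ell_1,\ell_2$. Then $x$ is a nonsingular zero of $Q_3|_{T_{\bt}}$. The claim now applies to $Y_{\bt}$, and the lemma follows.
\bigskip

Finally, let $K$ be totally imaginary, and suppose that three forms in $n\ge13$ variables have non-trivial zeros everywhere locally but none over $K$. Over this field one form in 5 variables has a non-trivial zero, and so do two forms in 9 variables, by \cite[Theorem C]{CSS}. Hence our forms are independent, and no non-zero member of $\cN$ has rank at most 4, since its kernel would contain a common zero.

By Lemma \ref{rank}(ii) the rank of $\cN$ is $n$. Moreover no pencil in $\cN$ has rank at most 8, since it would vanish on a $K$-subspace of dimension 5, where the third form has a zero. The two parts of Lemma \ref{descend} now show that (\ref{star}) holds. There are nonsingular zeros at the finite places by Lemma \ref{local}, and at the complex places by Lemma \ref{integral}. Theorem \ref{circle} then produces a zero over $K$, a contradiction.

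For $n=12$, take three quaternion division algebras over $K$ with disjoint sets of ramified places. Let $Q_1,Q_2,Q_3$ be their norm forms, in disjoint sets of variables. They have no non-trivial common zero over $K$. At each place one of them is isotropic, and we obtain a common zero by setting the other eight variables equal to zero. This completes the proof of Theorem \ref{imag}.

\end{document}
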